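\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\T}{\mathbb T}
\newcommand{\calS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Euler Equations on Arbitrary Simply Connected Domains]
{Trajectories and Uniqueness for the 2D Euler Equations \\ on Simply Connected Domains and on Polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that all bounded vorticity solutions to the 2D Euler equations on any bounded simply connected domain are Lagrangian, and that if the vorticity is non-negative, then no particle trajectory reaches the boundary. This answers two questions of Han and Zlato\v s. We also prove uniqueness for all non-negative bounded initial vorticities, with no hypothesis on their behavior near the boundary, on a class of domains that contains all polygons, all convex domains, and all piecewise $C^{1,1}$ Lipschitz Jordan domains.
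\end{abstract}

\maketitle

\section{Introduction and Main Results}

Let $\Omega\subseteq\R^2$ be a bounded simply connected open set. An ideal fluid in $\Omega$ has velocity $u$ and pressure $p$ obeying the Euler equations
\begin{equation}\label{1.1}
\partial_t u+(u\cdot\nabla)u=-\nabla p,\qquad \nabla\cdot u=0,
\end{equation}
with $u$ tangent to $\partial\Omega$. In terms of the vorticity $\omega:=\partial_{x_1}u_2-\partial_{x_2}u_1$, they become
\begin{equation}\label{1.2}
\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=-\nabla^\perp\Psi,\qquad \Psi:=-\Delta^{-1}\omega,
\end{equation}
where $\Delta$ is the Dirichlet Laplacian and $\nabla^\perp:=(-\partial_{x_2},\partial_{x_1})$. By a \emph{weak solution} we always mean a global one with bounded vorticity, as defined in Subsection \ref{S2.1}. G\'erard-Varet and Lacave \cite{GL} showed that one exists for each initial value $\omega_0\in L^\infty(\Omega)$.

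The velocity of a weak solution is log-Lipschitz away from $\partial\Omega$. Each $x\in\Omega$ therefore starts a unique particle trajectory
\[
\frac d{dt}X_t^x=u(t,X_t^x),\qquad X_0^x=x,
\]
which stays in $\Omega$ on a maximal time interval $[0,t_x)$. The solution is \emph{Lagrangian} if $t_x=\infty$ for a.e.~$x$ and, for each $t>0$, we have $\omega(t,X_t^x)=\omega_0(x)$ for a.e.~$x$. This rules out any exchange of vorticity with the boundary.

Yudovich \cite{Yud} proved that weak solutions are unique on smooth domains. His theorem has been extended to domains with finitely many corners of angles at most $\frac\pi2$ \cite{BDT,LMW,DT}. Agrawal and Nahmod \cite{AN2} extended it to a class of domains without corners that includes $C^{1,\alpha}$ domains with $\alpha>\frac12$. At a corner with a larger angle the velocity is typically far from log-Lipschitz, and much less is known (see \cite{Choi,Guo} for recent accounts). For vorticity that is not constant near such a corner, the only uniqueness result we know of is \cite{AN1}. It concerns an infinite sector with angle in $(\frac\pi2,\pi)$ and $\omega_0\ge0$ supported on one side of the bisector, so that the flow carries the vorticity away from the corner. As noted there, that method does not give global uniqueness on bounded domains, where the vorticity comes back.

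The other results for such corners assume that $\omega_0$ is constant near $\partial\Omega$ and show that trajectories stay in $\Omega$. This was done by Lacave \cite{Lac} for signed vorticity, and by Lacave and Zlato\v s \cite{LZ} and Han and Zlato\v s \cite{HZ1} for general vorticity on domains that have no angles larger than $\pi$. When such angles are present, trajectories of sign-changing solutions may hit $\partial\Omega$ \cite{KZ,LZ}. Our starting point is \cite[Theorem 1.1]{HZ2}. It treats non-negative solutions on Lipschitz domains whose tangent angle is the sum of a Dini continuous function and absolutely summable jumps. These solutions are shown to be Lagrangian, with trajectories approaching $\partial\Omega$ at most double-exponentially, and to be unique among non-negative solutions if $\omega_0$ is constant near $\partial\Omega$. Han and Zlato\v s also asked whether there is any domain on which a trajectory of a non-negative solution reaches the boundary, and whether non-Lagrangian solutions (of any sign) exist.

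Our first result removes all regularity hypotheses from their theorem. It shows that on bounded simply connected domains, the answer to both questions is no.

\begin{theorem}\label{T1}
Let $\Omega\subseteq\R^2$ be any bounded simply connected open set, and let $\omega$ be any weak solution on $\Omega$ with initial value $\omega_0\in L^\infty(\Omega)$.

(i) The solution $\omega$ is Lagrangian. In particular, $\|\omega(t,\cdot)\|_{L^p}$ is constant in time for each $p\in[1,\infty]$, and $\omega_0\ge0$ implies $\omega\ge0$.

(ii) If $\omega_0\ge0$, then $t_x=\infty$ for all $x\in\Omega$, and $x\mapsto X_t^x$ is a homeomorphism of $\Omega$ for each $t\ge0$. For each compact $K\subseteq\Omega$ there is $C_K=C_K(\Omega,\omega_0)$ such that
\begin{equation}\label{1.3}
\inf_{x\in K}\dist(X_t^x,\partial\Omega)\ge\exp\left(-C_K\,e^{C_0\|\omega_0\|_{L^\infty}t}\right)\qquad\text{for all }t\ge0,
\end{equation}
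where $C_0$ is an absolute constant.

(iii) If $\omega_0\ge0$ is constant near $\partial\Omega$, then $\omega$ is the only weak solution with initial value $\omega_0$.
\end{theorem}

Our second result removes the hypothesis that $\omega_0$ is constant near $\partial\Omega$. We say that $\Omega$ has \emph{bounded rotation} if it is a bounded Lipschitz domain, $\partial\Omega$ is a Jordan curve (oriented counter-clockwise) with a forward tangent at each point, and the argument of this tangent has bounded variation. The differential of this argument, divided by $\pi$, is then a signed measure $\bar\nu=\bar\nu_+-\bar\nu_-$ on $\partial\Omega$ with total mass $2$. An atom of mass $\alpha\in(-1,1)$ corresponds to a corner with interior angle $\pi(1-\alpha)$.

\begin{theorem}\label{T2}
Let $\Omega$ have bounded rotation. If it has corners with interior angle exactly $\frac\pi2$, assume that at each such corner $x_0$ we have
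\begin{equation}\label{1.4}
\int_{\partial\Omega}\big|\ln|x-x_0|\big|\,d\bar\nu_-(x)<\infty.
\end{equation}
Then for each $0\le\omega_0\in L^\infty(\Omega)$ there is exactly one weak solution with initial value $\omega_0$.
\end{theorem}

\emph{Remarks.} 1. Theorem \ref{T2} applies to all bounded convex domains, since these have $\bar\nu_-=0$. It also applies to all Jordan domains bounded by finitely many $C^{1,1}$ arcs that meet at angles in $(0,2\pi)$, and so to all polygons. It allows dense sets of corners as well.
\smallskip

2. By the examples in \cite{KZ,LZ}, part (ii) of Theorem \ref{T1} is false without the sign hypothesis. Non-positive $\omega_0$ are covered by both theorems after a reflection of $\Omega$.
\smallskip

3. We do not prove uniqueness for sign-changing $\omega_0$, nor for general $\omega_0\ge0$ on all the domains from \cite{HZ2}. Theorem \ref{T2} neither contains nor is contained in the result of \cite{AN2}. We do not know whether \eqref{1.4} is needed.
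\smallskip

Let us describe the proofs. For Theorem \ref{T1} we use the Lyapunov functions introduced in earlier work: a conformal distance to $\partial\Omega$ \cite{LZ,HZ1} in (i), and the stream function \cite{Lac,HZ2} in (ii). The difference is that we estimate them by conformally invariant inequalities for the Green's function, so the derivative of the Riemann mapping never has to be bounded.

For Theorem \ref{T2} we write the difference of two vorticities as the divergence of a vector field that solves the linearized trajectory equation. The strain near a corner is unbounded, but a non-negative vorticity drives the fluid past the corner in a known direction. We build a weight that decreases along the flow fast enough to offset the strain, and which is still in the Muckenhoupt class $A_2$. For a corner with angle $\pi(1-\alpha)$ this works when $|\alpha|<\frac12$. When $\alpha\ge\frac12$ the strain is only logarithmic, and when $\alpha\le-\frac12$ we reduce it by measuring vectors in an anisotropic norm. The use of a weight against a corner singularity comes from \cite{AN1}, where the weight is a power of time. Ours is closer to Alinhac's ghost weight \cite{Ali}. The anisotropic norm is related to the change of variables in \cite{AN2}, and the final limiting argument is a version of Yudovich's.

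We prove Theorem \ref{T1} in Section \ref{S2}. In Section \ref{S3} we deduce Theorem \ref{T2} from three lemmas, whose proofs occupy the last two sections.

\section{Proof of Theorem \ref{T1}}\label{S2}

\subsection{Weak solutions and conformal coordinates}\label{S2.1}

As in \cite{GL,HZ2}, a weak solution is a pair $(\omega,u)\in L^\infty((0,\infty);L^\infty(\Omega)\times L^2(\Omega))$ with $\omega=\nabla\times u$ that has the following two properties. For a.e.~$t$ we have $\int_\Omega u\cdot\nabla h\,dx=0$ whenever $h\in H^1_{\rm loc}(\Omega)$ and $\nabla h\in L^2(\Omega)$. And
\begin{equation}\label{2.1}
\int_0^\infty\!\!\int_\Omega\omega\,(\partial_t\varphi+u\cdot\nabla\varphi)\,dxdt=-\int_\Omega\omega_0\,\varphi(0,\cdot)\,dx\qquad\forall\varphi\in C_c^\infty([0,\infty)\times\Omega).
\end{equation}

Fix a conformal bijection $\calS:\D\to\Omega$, and let $G>0$ be the Green's function of $-\Delta$ on $\Omega$. The first property is conformally invariant. Pulling $u$ back to $\D$, we see that it means
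\[
u=-\nabla^\perp\Psi,\qquad \Psi(t,x)=\int_\Omega G(x,w)\,\omega(t,w)\,dw,\qquad \Psi(t,\cdot)\in H^1_0(\Omega).
\]
By \eqref{2.1}, we can change $\omega$ on a null set of times so that it is weak-$*$ continuous in $t$, with $\omega(0,\cdot)=\omega_0$. Then $\Psi$ and $u$ are continuous on $[0,\infty)\times\Omega$. On compact subsets of $\Omega$, and uniformly in $t$, the field $u$ is bounded and log-Lipschitz, and its $W^{1,p}$ norm is $O(p)$ for $p\ge2$.

For each $t>0$, the map $x\mapsto X_t^x$ preserves measure on $\{t_x>t\}$, and
\begin{equation}\label{2.2}
\omega(t,X_t^x)=\omega_0(x)\qquad\text{for a.e.~$x$ with $t_x>t$}.
\end{equation}
This is essentially \cite[Lemma 3.1]{HZ1}, and it is a local fact. Take $\chi,\tilde\chi\in C_c^\infty(\Omega)$ with $\tilde\chi=1$ near the support of $\chi$. Then $\chi\omega$ solves a transport equation on $\R^2$ with source $\omega u\cdot\nabla\chi$ and with the divergence-free, log-Lipschitz, Sobolev velocity $-\nabla^\perp(\tilde\chi\Psi)$. By \cite{DL}, it is given by Duhamel's formula along the measure-preserving flow of this velocity. The source vanishes on trajectories that stay in the interior of $\{\chi=1\}$, and we let this set exhaust $\Omega$.

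We will use coordinates $\zeta=s+iy$ in the upper half-plane $\HH$. Let
\[
\Pi(\zeta):=\calS(e^{i\zeta}),\qquad \rho:=|\Pi'|^2,\qquad \Sigma:=[0,2\pi)\times(0,\infty).
\]
Then $\Pi$ maps $\Sigma$ bijectively onto $\Omega\setminus\{\calS(0)\}$, with $dx=\rho\,d\zeta$. We identify functions on $\Omega$ with $2\pi$-periodic functions on $\HH$. For example, $y=-\ln|\calS^{-1}(x)|$ is a function on $\Omega$, and it tends to $0$ precisely at $\partial\Omega$. With $\psi:=\Psi\circ\Pi$ and $f:=\rho\,\omega\circ\Pi$ we have
\begin{equation}\label{2.3}
\psi(\zeta)=\int_\HH G_\HH(\zeta,\zeta')f(\zeta')\,d\zeta',\qquad G_\HH(\zeta,\zeta'):=\frac1{2\pi}\ln\frac{|\zeta-\bar\zeta'|}{|\zeta-\zeta'|},
\end{equation}
and particle trajectories satisfy
\begin{equation}\label{2.4}
\dot s=\psi_y/\rho,\qquad \dot y=-\psi_s/\rho.
\end{equation}

\subsection{Proof of (i)}

For $y\ne y'$, the function $s\mapsto G_\HH(s+iy,s'+iy')$ increases up to $s=s'$, then decreases, and it vanishes at $\pm\infty$. Hence
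\[
\int_\HH\frac{|\partial_sG_\HH(\zeta,\zeta')|}y\,d\zeta=\frac1\pi\int_0^\infty\ln\frac{y+y'}{|y-y'|}\,\frac{dy}y=\frac\pi2 .
\]
From \eqref{2.3}, \eqref{2.4}, and periodicity we obtain
\[
\int_\Omega|u\cdot\nabla\ln y|\,dx=\int_\Sigma\frac{|\psi_s|}y\,d\zeta\le\frac\pi2\int_\Sigma|f|\,d\zeta=\frac\pi2\|\omega(t,\cdot)\|_{L^1}.
\]
Since the flow preserves measure for as long as it is defined, for each $T>0$ we get
\[
\int_\Omega\int_0^{\min\{T,t_x\}}\left|\frac d{dt}\ln\min\{y(X_t^x),1\}\right|dtdx\le\frac\pi2\,T|\Omega|\,\|\omega\|_{L^\infty}.
\]
If $t_x\le T$, then $y(X_t^x)\to0$ as $t\to t_x$, so the inner integral is infinite. Thus $t_x=\infty$ for a.e.~$x$. The image of $X_t$ then has full measure in $\Omega$, and (i) follows from \eqref{2.2}.

\subsection{Proof of (ii)}

Let $H(r):=r\ln(e+\frac1r)$, which is increasing and concave on $(0,\infty)$.

\begin{lemma}\label{L2.1}
There is an absolute constant $C$ such that for all distinct $x,w\in\Omega$,
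\[
\int_\Omega|\nabla G(x,\cdot)|\,|\nabla G(w,\cdot)|\le C\,H(G(x,w)).
\]
\end{lemma}

\begin{proof}
Both sides are conformally invariant, so we can take $\Omega=\D$, $x=0$, and $w=r\in(0,1)$. Then $G(x,w)=\frac1{2\pi}\ln\frac1r$ and the left-hand side is
\[
\frac{1-r^2}{4\pi^2}\int_\D\frac{dz}{|z|\,|z-r|\,|1-rz|}.
\]
If $r\le\frac12$, this is at most $C\ln\frac1r$. If $r\ge\frac12$, then $|1-rz|\ge\max\{|z-r|,1-r\}$ shows that it is at most $C(1-r)\ln\frac2{1-r}$. Both bounds are at most $CH(\frac1{2\pi}\ln\frac1r)$.
\end{proof}

We can assume that $\omega_0\not\equiv0$, since otherwise $\omega\equiv0$ by (i). Let $M:=\|\omega_0\|_{L^\infty}$ and $N:=\|\omega_0\|_{L^1}$. By (i), $\omega(t,w)\,dw/N$ is a probability measure and $\Psi>0$. Lemma \ref{L2.1} and Jensen's inequality yield
\begin{equation}\label{2.5}
\int_\Omega|\nabla G(x,\cdot)|\,|u(t,\cdot)|\le C\int_\Omega H(G(x,w))\,\omega(t,w)\,dw\le C\Psi(t,x)\ln\left(e+\frac N{\Psi(t,x)}\right).
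\end{equation}

As in \cite{HZ2}, we test the equation with $h_n(G(x,\cdot))\in C_c^\infty(\Omega)$. Here $h_n$ is smooth, vanishes near $0$, is constant near $\infty$, and satisfies $0\le h_n'\le1$ and $h_n'\to1$ on $(0,\infty)$. By \eqref{2.5} and dominated convergence,
\[
\Psi(t_1,x)-\Psi(t_0,x)=\int_{t_0}^{t_1}\!\int_\Omega\nabla_wG(x,w)\cdot u(t,w)\,\omega(t,w)\,dwdt.
\]
Let $P(t):=\Psi(t,X_t^x)$. Since $u\cdot\nabla\Psi=0$, we have $\Psi(t,X^x_{t+h})-\Psi(t,X^x_t)=o(h)$ as $h\to0$. The last two displays and continuity of $\Psi$ then bound all Dini derivatives of $P$ in absolute value by $C_0MP\ln(e+N/P)$, with $C_0$ absolute. So $Z:=\ln(e+N/P)$ is locally Lipschitz with $|Z'|\le C_0MZ$, and
\begin{equation}\label{2.6}
\Psi(t,X_t^x)\ge N\exp\left(-Z(0)e^{C_0Mt}\right)\qquad\text{for }t\in[0,t_x).
\end{equation}

To turn this into a bound on the distance, apply the Koebe one-quarter and growth theorems \cite[Chapter 1]{Pom} to a conformal map of $\D$ onto $\Omega$ that sends $0$ to $x$. With $r:=e^{-2\pi G(x,w)}$ they give
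\[
|w-x|\le\frac{4r\dist(x,\partial\Omega)}{(1-r)^2}=\frac{\dist(x,\partial\Omega)}{\sinh^2(\pi G(x,w))}\le\frac{\dist(x,\partial\Omega)}{\pi^2G(x,w)^2}.
\]
Hence $\Psi(t,x)\le CM|\Omega|^{3/4}\dist(x,\partial\Omega)^{1/2}$. Since $Z(0)$ is bounded for $x\in K$, this and \eqref{2.6} prove $t_x=\infty$ and \eqref{1.3}. The same argument applies backwards in time, so $X_t$ is a homeomorphism of $\Omega$.

\subsection{Proof of (iii)}

This follows from (i), (ii), and \cite[Proposition 3.2]{LZ}, but a direct argument is short. Let $\omega_1,\omega_2$ be two solutions and fix $T>0$. By (i) and (ii), $\Theta:=\omega_1-\omega_2$ vanishes outside a fixed compact subset of $\Omega$ for $t\le T$. Let $\chi\in C_c^\infty(\Omega)$ equal $1$ on that set, and let $\phi:=\Psi_1-\Psi_2$. We have
\begin{equation}\label{2.7}
\partial_t\Theta=-\nabla\cdot\big(\Theta u_1+\omega_2(u_1-u_2)\big),
\end{equation}
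so $\phi$ is Lipschitz in time with values in $H^1_0(\Omega)$. Since $(u_1-u_2)\cdot\nabla\phi=0$, the energy $\mathcal E:=\|\nabla\phi\|_{L^2}^2$ satisfies for all $p\ge2$,
\[
\mathcal E'=-2\int_\Omega\Delta\phi\;\chi u_1\cdot\nabla\phi\,dx\le C\int_\Omega|D(\chi u_1)|\,|\nabla\phi|^2dx\le Cp\,\mathcal E^{1-1/p}.
\]
Here we integrated by parts and used that $\nabla\phi$ is bounded on the support of $\chi$. Thus $\mathcal E(t)\le(Ct)^p$, and taking $p\to\infty$ gives $\mathcal E=0$ for $t<1/C$. Finitely many repetitions cover $[0,T]$.

\section{Proof of Theorem \ref{T2}}\label{S3}

Let $\omega_1,\omega_2$ be weak solutions with the same initial value $\omega_0\ge0$, and assume again that $\omega_0\not\equiv0$. From now on, constants $C,c>0$ depend only on $\Omega$, $\|\omega_0\|_{L^1}$, and $\|\omega_0\|_{L^\infty}$. These norms are conserved by Theorem \ref{T1}(i). So it suffices to show that $\omega_1=\omega_2$ on $[0,T]$ for some $T>0$ that depends only on the same data.

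\subsection{A regularized velocity}

Let $L$ be large and $\delta:=e^{-L}$. Let $\eta_\delta$ be a standard radial mollifier supported in $B(0,\delta)$. Let $0\le\chi_\delta\le1$ be smooth, equal to $1$ on $B(0,1-4\delta)$, and supported in $B(0,1-2\delta)$. On $\D$ define
\[
\mu:=|\calS'|^2\,\omega_1\circ\calS,\qquad \mu^L:=\eta_\delta*(\chi_\delta\mu).
\]
Let $\Psi^L\circ\calS$ be the Green potential of $\mu^L$ on $\D$, and let $v:=-\nabla^\perp\Psi^L$. In the rest of the paper we write
\[
\psi:=\Psi^L\circ\Pi,\qquad f(\zeta):=e^{-2y}\mu^L(e^{i\zeta}).
\]
Then \eqref{2.3} holds, and \eqref{2.4} describes the trajectories of $v$. Koebe's distortion theorem shows that
\begin{equation}\label{3.1}
0\le f\le C\rho,\qquad|\nabla f|\le C\rho/\delta,\qquad f=0\ \text{ when }y<\delta.
\end{equation}

\begin{lemma}\label{L3.1}
For all large $L$, the field $v$ is continuous in time and smooth in space, and its flow $Y_t$ consists of measure-preserving diffeomorphisms of $\Omega$.
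\end{lemma}

\subsection{The weighted estimates and conclusion of the proof}

For a vector $\xi$ based at $\Pi(\zeta)$, let $\xi_1,\xi_2$ be its components in the orthonormal frame $(\Pi',i\Pi')/|\Pi'|$. Given a function $\kappa:\Omega\to(0,1]$ that equals $1$ near $\calS(0)$, let
\[
|\xi|_\kappa^2:=\kappa\,\xi_1^2+\kappa^{-1}\xi_2^2,\qquad\text{so that}\qquad\kappa|\xi|^2\le|\xi|_\kappa^2\le\kappa^{-1}|\xi|^2 .
\]

\begin{lemma}\label{L3.2}
There are $T_1,C_1>0$ and a locally Lipschitz $W:[0,T_1]\times\Omega\to(0,\infty)$, all independent of $L$, with the following property. For each large $L$ there is a locally Lipschitz $\kappa$ as above such that along each trajectory of $v$, each non-zero solution to $\dot\xi=Dv\,\xi$ satisfies
\[
\frac d{dt}\ln\left(W^{1/2}|\xi|_\kappa\right)\le C_1L-\frac L\kappa\qquad\text{for a.e.~}t\in[0,T_1].
\]
\end{lemma}

\begin{lemma}\label{L3.3}
The weight $W$ can be chosen so that the following also hold at each $t\in[0,T_1]$.

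(i) If $\phi\in H^1_0(\Omega)$ and $\Delta\phi=\nabla\cdot F$ in $\Omega$, then $\int_\Omega W|\nabla\phi|^2\le C\int_\Omega W|F|^2$.

(ii) We have $\int_\Omega W(|u_1|^2+|u_2|^2)\le C$ and $\int_\Omega W|u_1-v|^2\le Ce^{-c_1L}$, where $c_1>0$ is independent of $L$.
\end{lemma}

The constants $T_1,C_1,c_1$ depend on the same data as $C$. Let us now prove the theorem. By \eqref{2.7}, the difference $\Theta=\omega_1-\omega_2$ solves
\[
\partial_t\Theta+\nabla\cdot(\Theta v)=-\nabla\cdot g,\qquad g:=\Theta\,(u_1-v)+\omega_2\,(u_1-u_2),
\]
with $\Theta(0,\cdot)=0$. The field $g$ is locally bounded, so we can define $F$ by
\[
F(t,Y_t(x)):=DY_t(x)\int_0^tDY_\tau(x)^{-1}g(\tau,Y_\tau(x))\,d\tau .
\]
Given $t>0$ and $\varphi\in C_c^\infty(\Omega)$, we use the test function $\varphi\circ Y_t\circ Y_\tau^{-1}$, which is $C^1$ and compactly supported in $[0,t]\times\Omega$. This gives
\[
\int_\Omega\Theta(t,\cdot)\,\varphi=\int_0^t\!\int_\Omega g(\tau,\cdot)\cdot\nabla(\varphi\circ Y_t\circ Y_\tau^{-1})\,d\tau=\int_\Omega F(t,\cdot)\cdot\nabla\varphi .
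\]
Hence $\Delta(\Psi_1-\Psi_2)=\nabla\cdot F$, and Lemma \ref{L3.3} yields
\begin{equation}\label{3.2}
\int_\Omega W|u_1-u_2|^2\le C\int_\Omega W|F|^2,\qquad\int_\Omega W|g|^2\le C\int_\Omega W|u_1-u_2|^2+Ce^{-c_1L}.
\end{equation}

Along a trajectory of $v$, the vector $\xi(t):=F(t,Y_t(x))$ solves $\dot\xi=Dv\,\xi+g$ with $\xi(0)=0$. By Lemma \ref{L3.2} and Young's inequality, $n:=W^{1/2}|\xi|_\kappa$ satisfies
\[
\frac d{dt}n^2\le2\left(C_1L-\frac L\kappa\right)n^2+\frac L\kappa n^2+\frac\kappa LW|g|_\kappa^2\le2C_1Ln^2-LW|\xi|^2+\frac1LW|g|^2 .
\]
Multiply this by $e^{-2C_1Lt}$, and integrate over $t\in[0,T_1]$ and then over $x\in\Omega$. Since $Y_t$ preserves measure, we get
\[
\int_0^{T_1}e^{-2C_1Lt}\int_\Omega W|F|^2\,dxdt\le L^{-2}\int_0^{T_1}e^{-2C_1Lt}\int_\Omega W|g|^2\,dxdt .
\]
Let $\mathcal D:=\int_0^{T_1}e^{-2C_1Lt}\int_\Omega W|u_1-u_2|^2\,dxdt$, which is finite by Lemma \ref{L3.3}(ii). From \eqref{3.2} we obtain $\mathcal D\le CL^{-2}(\mathcal D+e^{-c_1L})$, so $\mathcal D\le e^{-c_1L}$ for all large $L$. With $T:=\min\{T_1,\frac{c_1}{4C_1}\}$ this gives
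\[
\int_0^T\!\!\int_\Omega W|u_1-u_2|^2\,dxdt\le e^{-c_1L/2}.
\]
The left-hand side does not depend on $L$, so it is zero. This proves Theorem \ref{T2}.

\section{Estimates on the Riemann Mapping and the Strain}\label{S4}

\subsection{The Riemann mapping}

Let $\nu$ be the pull-back of $\bar\nu$ to $\T:=\R/2\pi\mathbb Z$ via $\theta\mapsto\calS(e^{i\theta})$. The representation of $\calS'$ in terms of the tangent angle \cite[Theorem 3.15]{Pom} and an integration by parts give, as in \cite{HZ2},
\[
|\calS'(z)|=|\calS'(0)|\exp\left(-\int_\T\ln|z-e^{i\theta}|\,d\nu(\theta)\right).
\]
All atoms of $\nu$ are less than $1$, so $|\calS'(z)|\le C(1-|z|)^{c-1}$ and $\calS$ is H\"older continuous. Hence \eqref{1.4} implies $\int_\T|\ln|\theta-\theta_j||\,d\nu_-(\theta)<\infty$ whenever $\nu(\{\theta_j\})=\frac12$.

Let $d_\theta(\zeta):=\dist(\zeta,\theta+2\pi\mathbb Z)$. Using $|e^{i\zeta}-e^{i\theta}|=2e^{-y/2}|\sin\frac{\zeta-\theta}2|$, we get
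\begin{equation}\label{4.1}
\ell:=\ln\rho=-2\int_\T\ln d_\theta\,d\nu(\theta)+\ell_0,
\end{equation}
with $\ell_0$ bounded and Lipschitz on $\{0<y\le5\}$. For a positive measure $\lambda$ on $\T$ let
\[
m_\lambda(\zeta):=\int_\T\frac{d\lambda(\theta)}{d_\theta(\zeta)},\qquad m:=m_{|\nu|}.
\]
For $y\le1$ we have
\begin{equation}\label{4.2}
c\le m\le C/y,\qquad|\nabla\ell|\le2m+C,\qquad\rho\ge c_re^{-rm}\quad\text{for each }r>0.
\end{equation}
The last bound follows from $\ln\frac1d\le\frac r{2d}+C_r$.

Two finite sets of corners need separate treatment:
\[
J_+:=\{\theta:\nu(\{\theta\})\ge\tfrac12\},\qquad J_-:=\{\theta:\nu(\{\theta\})\le-\tfrac12\},\qquad J:=J_+\cup J_- .
\]
When working near $\theta_j\in J$, we write
\[
\alpha_j:=\nu(\{\theta_j\}),\qquad d:=d_{\theta_j},\qquad m_j:=m-|\alpha_j|/d,\qquad\rho_j(r):=\rho(\theta_j+ir).
\]
Note that $dm\ge\frac12$. Fix $\gamma\in(0,1)$ such that $|\alpha_j|-\frac\gamma2<\frac12$ for all $\theta_j\in J_-$. In integrals over balls we let $\rho:=0$ outside $\HH$.

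\begin{lemma}\label{L4.1}
(i) If $y\le1$ and $r\le1$, then $\int_{B(\zeta,r)}\rho\le Cr^2\rho(\zeta)e^{4rm(\zeta)}$.

(ii) We have $|\calS'|^2\in L^q(\D)$ for some $q>1$. The function
\[
U(\zeta):=1+\int_{B(\zeta,1)}\frac{\rho(\zeta')}{|\zeta-\zeta'|}\,d\zeta'
\]
lies in $L^p(\Sigma\cap\{y\le1\})$ for some $p>2$, and it is bounded on $\{y\le1\}$ outside any neighborhood of $J_+$.

(iii) There is $r_1\in(0,\frac18)$ such that for each $\theta_j\in J$ and $d(\zeta)\le r_1$,
\begin{equation}\label{4.3}
\frac{\rho(\zeta)}{\rho_j(d)}+\frac{\rho_j(d)}{\rho(\zeta)}\le C(1+dm_j).
\end{equation}
If $\theta_j\in J_+$, then $r\rho_j(r)\le Cr'\rho_j(r')$ for $0<r'\le r\le r_1$. If $\theta_j\in J_-$, then $\rho\le Cd\,y^{-1/2}$ for $d\le r_1$, and
\begin{equation}\label{4.4}
1+\gamma\le r\frac d{dr}\ln(r\rho_j(r))\le3\qquad\text{for }r\le r_1.
\end{equation}
\end{lemma}

\begin{proof}
(i) There is $\alpha_*<1$ such that $\nu_+(I)\le\alpha_*$ for all short enough intervals $I$. For $r$ bounded away from $0$ the claim follows from \eqref{4.2}, so we can assume that $I:=\{\theta:d_\theta(\zeta)<2r\}$ is such an interval. Let $\zeta'\in B(\zeta,r)$. For $\theta\notin I$ we have $|\ln(d_\theta(\zeta')/d_\theta(\zeta))|\le2r/d_\theta(\zeta)$. For $\theta\in I$ we have $\ln(d_\theta(\zeta')/d_\theta(\zeta))\le r/d_\theta(\zeta)$ and $d_\theta(\zeta),d_\theta(\zeta')\le3r$. So \eqref{4.1} yields
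\[
\frac{\rho(\zeta')}{\rho(\zeta)}\le Ce^{4rm(\zeta)}\exp\left(2\int_I\ln\frac{3r}{d_\theta(\zeta')}\,d\nu_+(\theta)\right).
\]
By Jensen's inequality, the last factor is at most an average over $\theta\in I$ of $(3r/d_\theta(\zeta'))^{2\alpha_*}$. Its integral over $B(\zeta,r)$ is therefore at most $Cr^2$.

(ii) The same use of Jensen's inequality shows that $\rho\in L^q$ near $\theta\in\T$ whenever $q\,\nu_+(\{\theta\})<1$. This allows some $q>1$ at each point, and some $q>2$ at each point outside $J_+$. The claims about $U$ follow from the Hardy--Littlewood--Sobolev and H\"older inequalities.

(iii) Take $r_1$ so small that $|\nu|(\{0<|\theta-\theta_j|<2r_1\})\le\frac14$. We compare \eqref{4.1} at $\zeta$ and at $\theta_j+id$. The atom at $\theta_j$ contributes equally at both points, and the set $|\theta-\theta_j|\ge2d$ contributes $O(1)$ to the difference. On $I:=\{0<|\theta-\theta_j|<2d\}$ we have
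\[
\left|\ln\frac{d_\theta(\zeta)}{d_\theta(\theta_j+id)}\right|\le\ln\frac{9d}{d_\theta(\zeta)} .
\]
Since $2|\nu|(I)\le1$, Jensen's inequality gives $\exp(2\int_I\ln\frac{9d}{d_\theta}\,d|\nu|)\le1+18dm_j$, which proves \eqref{4.3}.

Next, \eqref{4.1} and dominated convergence show that
\[
r\frac d{dr}\ln(r\rho_j(r))=1-2\int_\T\frac{r^2\,d\nu(\theta)}{r^2+|\theta-\theta_j|^2}+O(r)\to1-2\alpha_j\qquad\text{as }r\to0.
\]
After decreasing $r_1$, this gives \eqref{4.4}, as well as the claim for $\alpha_j>\frac12$. If $\alpha_j=\frac12$, then for $r'\le r$ we have
\[
\ln\frac{r\rho_j(r)}{r'\rho_j(r')}\le C+2\int_\T\ln\frac{d_\theta(\theta_j+ir)}{d_\theta(\theta_j+ir')}\,d\nu_-(\theta)\le C+2\int_\T\ln\frac C{|\theta-\theta_j|}\,d\nu_-(\theta)\le C.
\]
This is the only place where \eqref{1.4} is used. Finally, for $\theta_j\in J_-$ and $d\le r_1$, formula \eqref{4.1} gives $\rho\le Cd^{2|\alpha_j|}y^{-1/2}\le Cd\,y^{-1/2}$.
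\end{proof}

\subsection{The velocity near the boundary}

We have $\int_\Sigma f=\int_\D\chi_\delta\mu\ge\frac12\|\omega_0\|_{L^1}$ for large $L$, and $f\le C\rho$. So there is $r_2\in(0,r_1)$ such that
\begin{equation}\label{4.5}
\int_{\Sigma\cap\{2r_2\le y\le1/r_2\}}f\,d\zeta\ge c
\end{equation}
for all $t$ and all large $L$. In the rest of this section we only consider points with $y\le r_2/4$.

Let $\eps\in(0,\frac12)$ be a small parameter, to be fixed in Section \ref{S5}. Constants that depend on it are denoted $C_\eps$, and $L$ is assumed to be large depending on $\eps$. Write $h:=|\zeta-\zeta'|$ and define
\[
R:=\min\left\{r_2,\frac1{\eps m(\zeta)}\right\},\qquad V(t,\zeta):=\frac1{\rho(\zeta)}\int_{\{h\ge R\}}\partial_yG_\HH(\zeta,\zeta')f(t,\zeta')\,d\zeta'.
\]
By \eqref{4.2}, we have $R\ge4y$ when $\eps$ is small. We will see that $V>0$ and that the fluid moves parallel to the boundary with approximate speed $V$. We call a quantity $O(\Xi)$ if its absolute value is at most
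\[
C\eps\,mV+C_\eps L,\qquad\text{with $C$ independent of $\eps$ and $L$.}
\]

\begin{lemma}\label{L4.2}
We have $c\le\rho V\le CU$ and
\begin{equation}\label{4.6}
V+m\left|\frac{\psi_y}\rho-V\right|+\frac1\rho\left(|D^2\psi|+\frac{|\psi_s|}y\right)=O(\Xi).
\end{equation}
If $\theta_j\in J_+$, $d\le r_2/4$, and $dm_j\le1$, then
\begin{equation}\label{4.7}
V/d\le C\ln(1/y).
\end{equation}
If $\theta_j\in J_-$ and $d\le r_2/4$, then
\begin{equation}\label{4.8}
|D^2\psi|+|\psi_s|/y\le C(L\rho+dm).
\end{equation}
\end{lemma}

\begin{proof}
With all derivatives taken in $\zeta$, we have
\[
\partial_sG_\HH=-\frac{2(s-s')yy'}{\pi h^2|\zeta-\bar\zeta'|^2},\qquad\partial_yG_\HH=\frac{y'(h^2-2y(y-y'))}{\pi h^2|\zeta-\bar\zeta'|^2},\qquad|D^2G_\HH|\le\frac{Cy'}{h^2|\zeta-\bar\zeta'|}.
\]
Thus $|\nabla G_\HH|\le C/h$, $|D^2G_\HH|\le C/h^2$, and $|\partial_sG_\HH|/y\le C/(h(h+y))$. When $h\ge4y$, we also have
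\begin{equation}\label{4.9}
\frac{cy'}{h^2}\le\partial_yG_\HH\le\frac{Cy'}{h^2}\le\frac Ch,\qquad|D^2G_\HH|+\frac{|\partial_sG_\HH|}y\le\frac Ch\,\partial_yG_\HH .
\end{equation}
From $f\ge0$, \eqref{4.5}, and \eqref{4.9} we get $c\le\rho V\le CU$. (By periodicity, any region $\{h\ge c\}$ contributes at most $C$ to $\int fy'h^{-2}$ and to $\int fh^{-2}$.)

If $m\ge1/\eps$, then $V\le\eps mV$. Otherwise $\zeta$ is at distance at least $\eps/2$ from $J_+$, so $V\le CU/\rho\le C_\eps$ by \eqref{4.2} and Lemma \ref{L4.1}(ii). Hence $V=O(\Xi)$. Summing Lemma \ref{L4.1}(i) over dyadic radii and using $Rm\le1/\eps$, we get
\[
|\psi_y-\rho V|\le C\int_{\{h<R\}}\frac{\rho(\zeta')}h\,d\zeta'\le C_\eps R\rho\le C_\eps\frac\rho m .
\]

Let $Q:=|D^2\psi|+|\psi_s|/y$. On $B(\zeta,y/2)$ the function $\rho$ is comparable to $\rho(\zeta)$. This ball contributes at most $CL\rho$ to $Q$, because in the principal value integral for $D^2\psi$ we can use $|\nabla f|\le C\rho/\delta$ for $h<\delta$ and $f\le C\rho$ for $h\ge\delta$. Outside this ball, $f$ vanishes unless $h\ge\delta/4$. So there are at most $CL$ relevant dyadic scales below $1$, and Lemma \ref{L4.1}(i) shows that for any $r\le1$, the ball $B(\zeta,\max\{r,y/2\})$ contributes at most $Ce^{4rm}L\rho$ to $Q$.

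Take $r=R$. By \eqref{4.9}, the region $\{h\ge R\}$ contributes at most $C\rho V/R\le C\rho V(\eps m+1/r_2)$. Hence $Q/\rho=O(\Xi)$, and \eqref{4.6} is proved.

For \eqref{4.8}, take $r=\min\{1,1/m\}$ instead. Then $Q\le CL\rho+C\int_{\{h\ge r\}}fh^{-2}$. Lemma \ref{L4.1}(iii) gives $\int_{B(\zeta,r')}\rho\le C(d+r')(r')^{3/2}$ for $r'\le r_1/2$. Summing over dyadic $r'\ge r$, we bound the last integral by $C(dm^{1/2}+1)\le Cdm$.

For \eqref{4.7}, note that $m\le2/d$ and so $R\ge d$. If $d\le r\le r_1$, then $B(\zeta,r)\subseteq B(\theta_j+ir,3r)$, and Lemma \ref{L4.1}(i) gives $\int_{B(\zeta,r)}\rho\le Cr^2\rho_j(r)$. With the sum below taken over dyadic $r\in[d,r_1]$, Lemma \ref{L4.1}(iii) now yields
\[
\rho V\le C+C\sum_rr\rho_j(r)\le Cd\rho_j(d)\ln\frac1d\le Cd\rho\ln\frac1y .\qedhere
\]
\end{proof}

\subsection{The strain}

Fix $r_3\le r_2/4$ so small that the arcs $\{|\theta-\theta_j|\le2r_3\}$ with $\theta_j\in J$ are disjoint, and their union $I$ satisfies $|\nu|(I\setminus J)<\frac16$. Define
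\[
\sigma_0:=|\nu|\big|_{\T\setminus I}+3|\nu|\big|_{I\setminus J}+\sum_{\theta_j\in J_-}\left(|\alpha_j|-\frac\gamma2\right)\delta_{\theta_j},
\]
where $\delta_{\theta_j}$ is the Dirac mass. All atoms of $\sigma_0$ are less than $\frac12$, and none lies in $J_+$.

For $\theta_j\in J_-$ let $r_0=r_0(j,L)$ solve $r_0\rho_j(r_0)=1/L$. By \eqref{4.4}, it exists and satisfies $r_0\le\min\{\eps,r_3\}$ for large $L$. Let
\[
\kappa:=\min\{1,(d/r_0)^\gamma\}\quad\text{when $d\le r_3$ for some }\theta_j\in J_-,\qquad\kappa:=1\quad\text{otherwise.}
\]

\begin{lemma}\label{L4.3}
Let $\xi\ne0$ solve $\dot\xi=Dv\,\xi$ along a trajectory of $v$, and let $\Gamma:=\frac d{dt}\ln|\xi|_\kappa$. At a.e.~time at which $y\le r_2/4$, we have
\[
\Gamma+\frac L\kappa\le Vm_{\sigma_0}+C\ln\frac1y+O(\Xi).
\]
\end{lemma}

\begin{proof}
The pair $(\xi_1,\xi_2)$ equals $\rho^{1/2}$ times a solution to the linearization of \eqref{2.4}. So its derivative is $A(\xi_1,\xi_2)^T$, where
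\[
A_{11}=-A_{22}=\frac{\psi_{sy}}\rho-\frac{\dot s\ell_s-\dot y\ell_y}2,\qquad A_{12}=\frac{\psi_{yy}}\rho-\dot s\ell_y,\qquad A_{21}=-\frac{\psi_{ss}}\rho-\dot y\ell_s .
\]
By \eqref{4.2} and \eqref{4.6}, both $m|\dot s-V|$ and $m|\dot y|$ are $O(\Xi)$. Therefore
\begin{equation}\label{4.10}
A=V\begin{pmatrix}-\ell_s/2&-\ell_y\\0&\ell_s/2\end{pmatrix}+O(\Xi).
\end{equation}
The symmetric part of the displayed matrix has eigenvalues $\pm\frac12|\nabla\ell|$. Hence, at a.e.~time at which $\kappa=1$,
\begin{equation}\label{4.11}
\Gamma+L/\kappa\le Vm+O(\Xi).
\end{equation}
We consider three regions, and use repeatedly that $V=O(\Xi)$.

\emph{Away from $J$.} If $d_{\theta_j}>r_3$ for all $\theta_j\in J$, then $m\le m_{\sigma_0}+C$, so \eqref{4.11} suffices.

\emph{Near $\theta_j\in J_+$.} If $d\le r_3$, then $3m_j\le m_{\sigma_0}+C$. We have $V/d\le Vm_j$ when $dm_j\ge1$, and \eqref{4.7} otherwise. So $Vm\le2Vm_j+C\ln\frac1y$, and \eqref{4.11} again suffices.

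\emph{Near $\theta_j\in J_-$.} Let $d\le r_3$. Here $c\le\rho V\le C$ by Lemmas \ref{L4.1}(ii) and \ref{L4.2}, and
\begin{equation}\label{4.12}
\frac{|\alpha_j|-\gamma/2}d+3m_j\le m_{\sigma_0}+C.
\end{equation}
We first show that
\begin{equation}\label{4.13}
\frac L\kappa=O(\Xi)\qquad\text{and}\qquad\frac{\kappa V}d\le Vm_j+O(\Xi).
\end{equation}
If $d\ge\eps r_0$, then $L/\kappa\le L/\eps$. If $d\le\eps r_0$, then \eqref{4.3}, $dm\ge\frac12$, and \eqref{4.4} give
\[
\frac\rho m\le Cd\rho_j(d)\le\frac CL\left(\frac d{r_0}\right)^{1+\gamma}\le\frac{C\eps\kappa}L,
\]
so $L/\kappa\le C\eps m/\rho\le C\eps mV$. The second claim in \eqref{4.13} is clear if $\kappa\le\eps$ or $dm_j\ge1$. Otherwise $d\ge\eps^{1/\gamma}r_0$, so \eqref{4.3} and \eqref{4.4} give $d\rho\ge cd\rho_j(d)\ge c\eps^{3/\gamma}/L$. Then $V/d\le C/(d\rho)\le C_\eps L$, and \eqref{4.13} is proved.

If $d\ge r_0$, then $\kappa=1$, and the result follows from \eqref{4.11}--\eqref{4.13}. If $d<r_0$, then the equation for $(\kappa^{1/2}\xi_1,\kappa^{-1/2}\xi_2)$ yields
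\[
\Gamma\le\left|A_{11}+\frac{\dot\kappa}{2\kappa}\right|+\frac{\kappa|A_{12}|}2+\frac{|A_{21}|}{2\kappa}.
\]
Here $\dot\kappa/\kappa=\gamma V\partial_s\ln d+O(\Xi)$, while \eqref{4.1} gives $\big|\nabla\ell-2|\alpha_j|\nabla\ln d\big|\le2m_j+C$. So \eqref{4.10} and \eqref{4.13} show that
\begin{gather*}
\left|A_{11}+\frac{\dot\kappa}{2\kappa}\right|\le V\left(\frac{|\alpha_j|-\gamma/2}d+m_j\right)+O(\Xi),\\
\frac{\kappa|A_{12}|}2\le\frac{\kappa V}d+Vm_j+O(\Xi)\le2Vm_j+O(\Xi).
\end{gather*}
For the last term we use the exact formula for $A_{21}$, together with $|\ell_s|\le C/y$, \eqref{4.8}, and $d/\kappa\le r_0\le\eps$. We obtain
\[
\frac{|A_{21}|}\kappa\le C\frac L\kappa+C\frac d\kappa\,\frac m\rho\le C\frac L\kappa+C\eps mV=O(\Xi).
\]
Adding these bounds and using \eqref{4.12} and \eqref{4.13} finishes the proof.
\end{proof}

\section{Proofs of Lemmas \ref{L3.1}--\ref{L3.3}}\label{S5}

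\subsection{Proof of Lemma \ref{L3.1}}

By \eqref{2.1}, $\partial_t\mu$ is the divergence of a field that is bounded in $L^2(\D)$ uniformly in time. So $\mu^L$ is Lipschitz in time with values in each $C^k$. It is also non-negative, has mass at least $c$, and is supported in $\{|z|\le1-\delta\}$. Hence $\Psi^L\circ\calS$ is comparable to $1-|z|$, and $|\partial_t\Psi^L|\le C_L\Psi^L$, with constants depending on $L$. Since $v\cdot\nabla\Psi^L=0$, the function $\ln\Psi^L$ is Lipschitz in time along trajectories of $v$. These therefore cannot reach $\partial\Omega$ in either time direction, and the rest is standard because $\nabla\cdot v=0$.

\subsection{Proof of Lemma \ref{L3.2}}

Let $\sigma:=\sigma_0+a|\nu|$. We fix $a>0$ and $\beta\in(\frac14,\frac12)$ so that all atoms of $\sigma$ are less than $\beta$, and those in $J_+$ are less than $\beta/2$. For $N>0$ let
\[
E:=\{s\in\T:|\nu|((s-r,s+r))\le Nr\text{ for all }r>0\}.
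\]
This set is closed and disjoint from $J$, and $|\T\setminus E|\le C/N$ by the Hardy--Littlewood maximal inequality.

The weight will behave like $y^{2q(s)}$, where $q$ increases at the rate $2\sigma$. To be periodic and small, $q$ must also decrease somewhere. We let it do so on $E$, above which the flow is slow.

\emph{Step 1: The exponent.} We claim that for a large enough $N$ there are a periodic function $q$ and a bounded periodic $k\ge0$ that vanishes outside $E$, such that
\begin{equation}\label{5.1}
dq=2\sigma-k\,ds,\qquad\beta_1:=\sup|q|<\tfrac12,\qquad q\ge0\ \text{ near }J_+ .
\end{equation}
Choose points $s_0<\dots<s_n=s_0+2\pi$ that are not atoms of $\sigma$ (and so not in $J$), such that $\sigma_i:=\sigma((s_{i-1},s_i))<\beta$ for all $i$. We also require that $\sigma_i\le\beta/2$ if $(s_{i-1},s_i)$ meets $J_+$. Let $\tilde q$ be periodic, with
\[
\tilde q(s):=2\sigma((s_{i-1},s])-(2\sigma_i-\beta)_+\qquad\text{for }s\in[s_{i-1},s_i).
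\]
Then $|\tilde q|\le\beta$, $\tilde q\ge0$ near $J_+$, and $\tilde q(s_i-)\ge0\ge\tilde q(s_i)$. So $d\tilde q$ equals $2\sigma$ minus non-negative point masses at the $s_i$.

Take disjoint open intervals $I_i\ni s_i$ whose closures avoid $J_+$ and for which $\beta+2\sigma(I_i)<\frac12$. Then fix $N$ so that $|E\cap I_i|>0$ for all $i$. We obtain $q$ by spreading the point mass at $s_i$ uniformly over $E\cap I_i$. Outside the $I_i$ we have $q=\tilde q$. On $I_i$, the function $q$ is within $2\sigma(I_i)$ of a convex combination of $\tilde q(s_i-)$ and $\tilde q(s_i)$. This proves \eqref{5.1}.

If $s\in E$, then $\int_\T|\ln|s-\theta||\,d|\nu|(\theta)\le C$, so \eqref{4.1} gives $\rho(s+iy)\ge c$ for $y\le1$. The kernel bounds in the proof of Lemma \ref{L4.2} show that
\begin{equation}\label{5.2}
|\nabla\psi|+|\nabla(\Psi_1\circ\Pi)|+|\nabla(\Psi_2\circ\Pi)|\le CU\qquad\text{for }y\le1 .
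\end{equation}
Since $E$ is at a positive distance from $J_+$, it follows that
\begin{equation}\label{5.3}
|\dot s|\le C\qquad\text{when $s\in E$ and $y\le1$}.
\end{equation}

\emph{Step 2: The weight.} Extend $\sigma$ periodically to $\R$ and write $q=q_1-q_2$, with $dq_1=2\sigma$ and $q_2'=k$. Let $K_r(s):=\frac12r^2(s^2+r^2)^{-3/2}$, which is a probability density with $\int_\R|s|K_r(s)\,ds=r$. With $B\ge1$ to be chosen, define $W:=e^{-2\Phi}$, where $\Phi:=0$ for $y\ge1$ and
\[
\Phi(t,\zeta):=\int_y^1\big[(K_r*q_1)(s)-q_2(s)\big]\frac{dr}r+Bt\ln\frac1y\qquad\text{for }y\le1 .
\]
The bracket equals $K_r*q+(K_r*q_2-q_2)$. So it is periodic in $s$ and, since $q_2$ is Lipschitz, it equals $K_r*q+O(r)$. Hence
\begin{equation}\label{5.4}
|y\,\partial_y\Phi|\le\beta_1+Bt+Cy.
\end{equation}
Also, $\int_y^12K_r(s)\frac{dr}r=(s^2+y^2)^{-1/2}-(s^2+1)^{-1/2}$, which is $O(|s|^{-3})$ for large $|s|$. Therefore
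\begin{equation}\label{5.5}
\partial_s\Phi=m_{\sigma_0}+am-k(s)\ln\frac1y+O(1).
\end{equation}

\emph{Step 3: Differentiation along trajectories.} Assume that $Bt\le1$, and first let $y\le r_2/4$. Since $E$ is closed, \eqref{5.3} shows that $|\frac d{dt}q_2(s(t))|\le C$ a.e. By \eqref{4.6}, the quantities $V$, $m|\dot s-V|$, and $\dot y/y$ are all $O(\Xi)$. From \eqref{5.4} and \eqref{5.5} we thus get
\[
\frac d{dt}\Phi\ge Vm_{\sigma_0}+amV+(B-C)\ln\frac1y+O(\Xi).
\]
Subtracting this from the estimate in Lemma \ref{L4.3} yields
\[
\frac d{dt}\ln\left(W^{1/2}|\xi|_\kappa\right)+\frac L\kappa\le(C\eps-a)mV+(C-B)\ln\frac1y+C_\eps L,
\]
with $C$ independent of $\eps$, $B$, and $L$. We now fix $\eps\le a/C$ and $B\ge C$, and then $T_1>0$ such that $\beta_2:=\beta_1+BT_1<\frac12$. This gives the desired bound when $y\le r_2/4$.

On the compact subset $\{y\ge r_2/4\}$ of $\Omega$ we have $\kappa=1$, the function $\Phi$ is Lipschitz, and $|v|\le C$. We also have $|Dv|\le CL$ there, because $|\mu^L|+\delta|\nabla\mu^L|\le C$ on a neighborhood of the corresponding subset of $\D$. So the bound holds there as well.

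\subsection{Proof of Lemma \ref{L3.3}}

(i) By \eqref{5.4} and \eqref{5.5}, we have $|\nabla\Phi|\le C/y$, and
\[
|\Phi(t,s+iy)-\Phi(t,s_*+ir)|\le\beta_2\ln\frac ry+C\qquad\text{when }|s-s_*|\le r\text{ and }0<y\le r\le1 .
\]
So $\Phi$ has bounded oscillation on balls whose radius is at most half the distance of their center from the boundary. Since $2\beta_2<1$, the product of the averages of $W$ and $W^{-1}$ over each box $\{|s-s_*|\le r,\,y\le r\}$ is also at most $C$. It follows that $\tilde W:=W\circ\calS$, extended to $\R^2$ by $\tilde W(z):=\tilde W(1/\bar z)$, is an $A_2$ weight, uniformly in $t\le T_1$. Moreover,
\begin{equation}\label{5.6}
W^{\pm1}\le Cy^{-2\beta_2}\qquad\text{for }y\le1.
\end{equation}

We can assume that $\int_\Omega W|F|^2<\infty$. In complex notation, let $\tilde\phi:=\phi\circ\calS$ and $\tilde F:=\overline{\calS'}\,F\circ\calS$. Then $\Delta\tilde\phi=\nabla\cdot\tilde F$ on $\D$, and the claim is equivalent to $\int_\D\tilde W|\nabla\tilde\phi|^2\le C\int_\D\tilde W|\tilde F|^2$. By \eqref{5.6} and H\"older's inequality, $\tilde F\in L^{p_0}(\D)$ for some $p_0\in(1,2)$. Solutions to the Dirichlet problem in $W_0^{1,p_0}(\D)$ are unique, so
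\[
\tilde\phi(z)=\int_\D\nabla_{z'}G_\D(z,z')\cdot\tilde F(z')\,dz',\qquad G_\D(z,z'):=\frac1{2\pi}\ln\frac{|1-z\bar z'|}{|z-z'|}.
\]
Hence $\partial_z\tilde\phi$ is a linear combination of three terms: the complex conjugate of $\tilde F$, the Beurling transform (with kernel $(z-z')^{-2}$) of $\tilde F$ extended by zero, and the Bergman projection (with kernel $(1-z\bar z')^{-2}$) of the conjugate of $\tilde F$. The Beurling transform is bounded on $L^2$ with any $A_2$ weight \cite{CF}. The Bergman projection is bounded on $L^2$ with any weight that satisfies the $A_2$ condition on Carleson boxes \cite{BB}. Both norms are controlled by the $A_2$ constant, and (i) follows.

(ii) Near $J_+$ we have $q\ge0$, so $K_r*q\ge-Cr$ on a smaller neighborhood. Thus $\Phi\ge-C$ and $W\le C$ near $J_+$. Elsewhere $U\le C$, while $W$ is integrable by \eqref{5.6}. With $p>2$ from Lemma \ref{L4.1}(ii) and $\Sigma_1:=\Sigma\cap\{y\le1\}$, we therefore have
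\begin{equation}\label{5.7}
\int_{\Sigma_1}WU^p\,d\zeta\le C.
\end{equation}
The Dirichlet integral is conformally invariant and $W=1$ for $y\ge1$. So \eqref{5.2} and \eqref{5.7} prove the first claim.

For the second, recall that $\mu$ is bounded in $L^{p_1}(\D)$ for some $p_1\in(1,2)$, and let $p_1'$ be the dual exponent. If $\varphi\in H^1_0(\D)$ with $\|\nabla\varphi\|_{L^2}=1$ is extended by zero, then
\[
\left|\int_\D(\mu-\mu^L)\varphi\right|\le C\|(1-\chi_\delta)\varphi\|_{L^{p_1'}}+C\|\varphi-\eta_\delta*\varphi\|_{L^{p_1'}}\le C\delta^c .
\]
The last step holds because both functions have $L^2$ norm at most $C\delta^{1/4}$ and $L^{2p_1'}$ norm at most $C$. Hence $D:=|\nabla(\Psi_1\circ\Pi-\psi)|$ satisfies $\|D\|_{L^2(\Sigma)}\le C\delta^c$, which settles the region $y\ge1$. For a small enough $b>0$, H\"older's inequality and \eqref{5.6} give
\[
\int_{\Sigma_1}WD^b\,d\zeta\le\|D\|_{L^2(\Sigma)}^b\left(\int_{\Sigma_1}W^{2/(2-b)}\,d\zeta\right)^{1-b/2}\le C\delta^{cb}.
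\]
We also have $\int_{\Sigma_1}WD^p\,d\zeta\le C$ by \eqref{5.2} and \eqref{5.7}. Interpolation between the exponents $b<2<p$ yields $\int_{\Sigma_1}WD^2\,d\zeta\le C\delta^{c_1}=Ce^{-c_1L}$ for some $c_1>0$, and the proof is complete.

\end{document}
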